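\documentclass[11pt,a4paper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Cam}{\ensuremath{(\mathrm{C}_{\mathrm{am}})}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}

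\title{Sparse markers on cube complexes and embeddings\\
of amenable groups into simple amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every countable amenable group embeds in a two-generated
simple amenable group, which can be taken to be torsion if the given group
is torsion. This settles the question, raised by Kionke and Schesler, of
which groups embed in finitely generated simple amenable groups.

The proof constructs amenable quotients of groups that are hyperbolic
relative to amenable subgroups and act suitably on CAT(0) cube complexes.
The peripheral subgroups need not be residually finite. Sparse markers on
the hyperplanes replace finite covers, and produce almost co-amenable
subgroups that Dehn filling can make finite.

It also follows that an amalgam of two countable amenable groups over a
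finite subgroup is residually amenable.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let a finitely generated group $\Gamma$ act cocompactly on a CAT(0) cube
complex $X$ with at least one edge. We say that the action satisfies \Cam\
if the edge stabilizers are finite, $\Gamma$ is hyperbolic relative to
infinite amenable subgroups $B_1,\ldots,B_s$, and the infinite vertex
stabilizers are exactly the conjugates of the $B_i$. The basic example is an
amalgam of two finitely generated amenable groups over a finite subgroup,
acting on its Bass--Serre tree.

We use these actions to study subgroups of simple amenable groups. Every
countable group embeds in a two-generated simple group \cite{Gor,Sch}.
Infinite finitely generated simple amenable groups were first found by
Juschenko and Monod \cite{JM}. Kionke and Schesler
\cite[Introduction]{KS} asked which groups embed in such groups, and proved
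that all finitely generated residually finite amenable groups do.

\subsection*{Main results}

\paragraph{Embeddings into simple amenable groups.}
The two obvious necessary conditions are sufficient.

\begin{mainthm}[Simple amenable overgroups]\label{thm:A}
Every countable amenable group $G$ embeds in an infinite, two-generated,
simple, amenable group. If $G$ is torsion, the overgroup can be chosen
torsion.
\end{mainthm}

Proposition~\ref{pro:amalgam} places $G$ in a two-generated amalgam of an
amenable group and a finite group, so that every nontrivial element of $G$
normally generates the amalgam. It remains to find one nontrivial amenable
quotient of this amalgam.

\paragraph{Amenable quotients.}
Such quotients exist whenever \Cam\ holds.

\begin{mainthm}[Amenable quotients preserving the peripheral subgroups]
\label{thm:B}
Let $\Gamma\curvearrowright X$ satisfy \Cam, and let $F\subset\Gamma$ be
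finite. There is an epimorphism from $\Gamma$ onto an amenable group which is
injective on $F$ and on each $B_i$. If all the $B_i$ are torsion, the
quotient can be chosen torsion.
\end{mainthm}

Call a subgroup \emph{tame} if it is finitely generated and its orbit maps to
$X$ are quasi-isometric embeddings. The proof alternates two steps.
Theorem~\ref{thm:folner} finds a tame subgroup $H$ such that
$H\backslash\Gamma$ contains an almost invariant finite set.
Theorem~\ref{thm:finite} finds a quotient of $\Gamma$ which again satisfies
\Cam, with the same peripheral subgroups, and in which $H$ is finite. That
quotient carries an almost invariant probability measure, and the limit of
the successive quotients is amenable.

\begin{maincor}[Amalgams over finite subgroups]\label{cor:C}
Let $G_1,G_2$ be countable amenable groups with a common finite subgroup $C$.
Then $G_1*_CG_2$ is residually amenable, and it has an amenable quotient in
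which both factors embed.
\end{maincor}

For countable groups, this gives positive answers to
\cite[Questions~2 and~3]{KN}.

\paragraph{Sparse markers.}
Sparse markers also appear in Zhang's construction of simple amenable torsion groups
of exponential growth \cite{Zhang}. There an action is extended by an
auxiliary coding, given by sparse markers or by a Toeplitz word whose holes
are filled periodically in stages. The extension leaves the orbital graphs
unchanged, while the added coding changes the group that one obtains. We
work with a cube complex rather than an orbital line. Our
coding marks a sparse random set of hyperplanes, which cuts every infinite
link into finite blocks and avoids most balls of a given radius. We then
make the coding periodic in finitely many stages, leaving only the markers
as holes. The group of periods is the subgroup $H$. No theorem of
\cite{Zhang} is needed in the proofs.

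The periodic stages adapt Agol's coloring and gluing argument \cite{Agol};
see also \cite{Shep}. Theorem~\ref{thm:finite} is a relative form of Wise's
special quotient theorem \cite{Wise}. Its proof uses the induction on height
from the appendix to \cite{Agol}, and the filling theorems of Groves and
Manning \cite{GMwide,GMimproper}. The walls it requires are related to those
of cubical small cancellation theory \cite{Wise} and to the bent hyperplanes
of \cite{FH}. Amenable direct limits of non-elementary hyperbolic groups
appear in \cite{OOS}.

\subsection*{Comparison of the hypotheses}

The simple overgroups of \cite{KS} are locally embeddable into finite groups
(LEF). So are the simple groups of \cite{JM,Nek,Zhang}, because they lie in
topological full groups of minimal Cantor $\Z$-systems \cite{GrM}. None of
them can contain a finitely presented group which is not residually finite,
such as Houghton's amenable group $H_3$. The recent finitely presented simple
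amenable group of \cite{OAI} is not LEF, but we know of no general embedding
theorem derived from it.

The same obstacle appears on the cubical side. The relative version of
Agol's theorem in \cite{EG22} assumes residually finite peripheral subgroups.
The groups to which we apply Theorem~\ref{thm:B} in the proof of
Theorem~\ref{thm:A} have no proper subgroups of finite index. We therefore
use separability only inside tame subgroups.

\begin{rem}[What is not controlled]
The construction adds torsion and gives no upper bound on word growth.
It also does not provide finite presentations.
\end{rem}

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects facts on convex subcomplexes and states the
results we quote. Section~\ref{sec:finite} proves that tame subgroups can be
made finite. Section~\ref{sec:markers} constructs the marker coding and its
periodic models. Section~\ref{sec:construction} proves the main results.

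\section{Preliminaries}\label{sec:prelim}

Throughout Sections~\ref{sec:prelim}--\ref{sec:markers}, the action
$\Gamma\curvearrowright X$ satisfies \Cam. Then $X$ is finite-dimensional,
each edge lies in finitely many cubes, and each $B_i$ is finitely generated
\cite{OsinMem}. An \emph{admissible quotient} is an epimorphism
$\Gamma\to\bar\Gamma$, injective on each $B_i$, such that $\bar\Gamma$ has an
action satisfying \Cam\ with the images of the $B_i$ as peripheral subgroups.
Compositions of admissible quotients are admissible.

\subsection*{Convex subcomplexes and projections}

Distances and geodesics are taken in the $1$-skeleton. We write $W_e$ for the
hyperplane dual to an edge $e$, and $N(W)$ for the carrier of a hyperplane
$W$. The following facts are standard; see \cite{Wise,CFI}.

A convex subcomplex $E$ has a $1$-Lipschitz gate map $\pi_E$. The hyperplanes
separating $\pi_E(x)$ from $\pi_E(y)$ are those which cross $E$ and separate
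$x$ from $y$. If $E'$ is also convex, then $\pi_E(E')$ and $\pi_{E'}(E)$ are
convex, and they are the ends of an isometrically embedded product
$\pi_E(E')\times I$. Here $I$ is a shortest path from $E$ to $E'$, and every
hyperplane crossing $I$ separates $E$ from $E'$. If $E$ meets $E'$, both ends
equal $E\cap E'$. Finitely many pairwise intersecting convex subcomplexes
have a common vertex. A local isometry from a connected cube complex to $X$
is an embedding with convex image.

Define the \emph{overlap}
$\ov(E,E')=\diam\pi_E(E')=\diam\pi_{E'}(E)$. If two vertices of $E'$ at
distance $L$ lie within $c$ of $E$, then $\ov(E,E')\geq L-2c$.

The $1$-skeleton of $X$ is quasi-isometric to the coned-off Cayley graph of
$\Gamma$ \cite{CC}, so it is $\delta$-hyperbolic for some $\delta$. It
therefore contains no large isometric square grids, and we fix an integer
$\kappa$ such that, for all convex $E,E'$,
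\begin{equation}\label{eq:thin}
 d(E,E')>\kappa\quad\Longrightarrow\quad\ov(E,E')\leq\kappa.
\end{equation}

\begin{lem}[Projections from far away]\label{lem:shadow}
Let $E$ be convex. If more than $\kappa$ hyperplanes separate $\{x,z\}$ from
$E$, then $d(\pi_E(x),\pi_E(z))\leq\kappa$. This applies when $z$ lies on a
geodesic from a vertex $o$ to $x$ and $d(z,E)>d(o,E)+\kappa$.
\end{lem}
\begin{proof}
Apply \eqref{eq:thin} to $E$ and the convex hull of $\{x,z\}$. In the second
situation, more than $\kappa$ hyperplanes separate $z$ from $E\cup\{o\}$, and
the geodesic does not cross them again after $z$.
\end{proof}

\subsection*{Tame subgroups and cores}

A subgroup is tame if and only if it is relatively quasiconvex and meets
every conjugate of every $B_i$ in a finite group
\cite[Section~4.2]{OsinMem}. Tameness is invariant under commensurability.
An element of infinite order which is not conjugate into any $B_i$ generates
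a tame subgroup.

\begin{Def}[Cores]
A \emph{core} for a tame subgroup $M$ is an $M$-invariant convex subcomplex,
with at least one edge, on which $M$ acts cocompactly.
\end{Def}

By the convex core theorem of Einstein and Groves \cite{EG22}, every finite
subset of $X$ lies in a core for $M$. Their theorem concerns full relatively
quasiconvex subgroups in relatively geometric actions, which includes our
situation.

A core $C$ for $M$ is locally finite, and $M$ has finite index in $\Stab(C)$
because edge stabilizers are finite. Any two cores for $M$ are at finite
Hausdorff distance. Conversely, a subgroup which acts cocompactly, with
finite vertex stabilizers, on a convex subcomplex is tame. In particular,
$\Stab(W)$ is tame with core $N(W)$.

\begin{lem}[Overlaps of cores]\label{lem:overlap}
Let $C$ be a core for $M$, and let $\cA$ be the $\Gamma$-orbit of a core.
\begin{enumerate}[label=(\roman*)]
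\item Each edge lies in finitely many members of $\cA$.
\item The members $A\in\cA$ with $\ov(C,A)>\kappa$ form finitely many
$M$-orbits.
\item For $A\in\cA$, the group $M\cap\Stab(A)$ acts cocompactly on
$\pi_C(A)$. Hence it is tame, and it is infinite exactly when
$\ov(C,A)=\infty$.
\end{enumerate}
In particular, the intersection of two tame subgroups is tame.
\end{lem}
\begin{proof}
The stabilizer of a core has finitely many orbits on its edges, and edge
stabilizers are finite. This gives (i). If $\ov(C,A)\leq\kappa$, then
$\pi_C(A)$ is finite and (iii) is clear. Otherwise \eqref{eq:thin} shows that
each edge of $\pi_C(A)$ is joined to an edge of $A$ by a chain of at most
$\kappa$ squares. By (i), a given edge lies in $\pi_C(A)$ for only finitely
many such $A$. So the pairs $(e,A)$ with $\ov(C,A)>\kappa$ and
$e\subset\pi_C(A)$ form finitely many $M$-orbits. This proves (ii) and (iii).
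\end{proof}

\subsection*{Separability and Dehn filling}

A family of subgroups $H_i$ of a group is \emph{almost malnormal} if
$H_i\cap gH_jg^{-1}$ is finite unless $i=j$ and $g\in H_i$.

\begin{thm}[Agol, Haglund--Wise, Wise]\label{thm:special}
Let $H$ be a hyperbolic group acting properly and cocompactly on a CAT(0)
cube complex.
\begin{enumerate}[label=(\roman*)]
\item Every quasiconvex subgroup of $H$ is separable.
\item Let $H_1,\ldots,H_m$ be an almost malnormal family of quasiconvex
subgroups. There are finite-index subgroups $\dot H_i\leq H_i$ such that, for
all finite-index normal subgroups $N_i\lhd H_i$ with $N_i\leq\dot H_i$, some
finite-index normal subgroup $H'\lhd H$ satisfies $H'\cap H_i=N_i$ for
every $i$.
\end{enumerate}
\end{thm}

Part (i) follows from \cite{Agol,HW}. Part (ii) is the usual consequence of
\cite{Agol} and the malnormal special quotient theorem \cite{Wise,AGM}; see
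\cite[Theorem~3.14]{Shep}. The theorem applies to every tame group, and a
tame subgroup of a tame group is quasiconvex in it.

\begin{lem}[Moving a subcomplex far from itself]\label{lem:sep}
Let $C$ be a core for $M$, and let $J\leq M$ act cocompactly on a convex
subcomplex $F\subseteq C$. For every $L$, there is a finite-index subgroup
$M'\leq M$ containing $J$ such that $d(F,mF)>L$ for all $m\in M'\setminus J$.
\end{lem}
\begin{proof}
The elements $m\in M$ with $d(F,mF)\leq L$ form finitely many double cosets
$JmJ$. By Theorem~\ref{thm:special}(i), we can choose $M'\geq J$ to omit a
representative of each of them other than $J$.
\end{proof}

Let a finitely generated group $\Lambda$ be hyperbolic relative to a finite
family $\cP$. A \emph{filling} is a quotient $\bar\Lambda=\Lambda/K$, where
$K$ is normally generated by subgroups $N_P\lhd P$, $P\in\cP$. A statement
holds for \emph{sufficiently long} fillings if it holds whenever the $N_P$
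avoid a certain finite set $S\subset\Lambda\setminus\{1\}$. Let $H$ be
relatively quasiconvex. A statement holds for \emph{sufficiently long and
$H$-wide} fillings if it holds whenever, in addition,
$S\cap DN_P\subseteq D$ for each of the finitely many groups
$D=P\cap gHg^{-1}$ chosen to represent the maximal parabolic subgroups
of $H$.

The \emph{height} of $H$ is the largest number of distinct points of
$\Lambda/H$ whose common stabilizer is infinite. The \emph{relative height}
is defined in the same way, with a common stabilizer that is infinite and not
parabolic. Relatively quasiconvex subgroups have finite relative height
\cite{HrW09}, so tame subgroups have finite height.

\begin{thm}[Osin, Groves--Manning]\label{thm:filling}
Let $(\Lambda,\cP)$ be as above.
\begin{enumerate}[label=(\roman*)]
\item For sufficiently long fillings, the groups $P/N_P$ embed in
$\bar\Lambda$, which is hyperbolic relative to them.
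\item Let $\Lambda$ act cocompactly on a CAT(0) cube complex $Z$. Suppose
that each $P\in\cP$ fixes a point, and that each infinite cell stabilizer has
finite index in a conjugate of a member of $\cP$. Then $K\backslash Z$ is a
CAT(0) cube complex for all sufficiently long fillings in which $N_P$ fixes
pointwise every cell whose stabilizer has finite index in $P$.
\item Let $H$ be relatively quasiconvex and $F\subset\Lambda\setminus H$
finite. For sufficiently long and $H$-wide fillings, the image $\bar H$ is
relatively quasiconvex, is disjoint from the image of $F$, and has relative
height at most that of $H$. Moreover, each $\bar h\in\bar H$ has a preimage
$h\in H$ such that, in the cusped spaces, geodesics from $1$ to $\bar h$ lie
uniformly close to the image of a geodesic from $1$ to $h$.
\end{enumerate}
\end{thm}

Part (i) is \cite[Theorem~1.1]{OsinFill}. Part (ii) is from
\cite[Section~6]{GMimproper}; see \cite[Proposition~2.3]{EG20}. For (iii),
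see \cite[Corollary~4.3, Propositions~4.5 and~4.7, and Section~7]{GMwide}.

\section{Admissible quotients in which tame subgroups are finite}
\label{sec:finite}

To fill a malnormal family of tame subgroups without losing \Cam, we first
build a new cube complex in which this family is elliptic.

\subsection{Combinations of tame subgroups}

The next lemma is a variant of the combination theorems of \cite{Git,MP}. We
prove it because we need to control projections.

\begin{lem}[Combination along a family of cores]\label{lem:comb}
For every $b$ there is $c$ with the following property. Let $C$ be a core for
$M_0$. Let $\cA$ be a union of finitely many $M_0$-orbits of cores, each
meeting $C$, with $\ov(A,A')\leq b$ for distinct $A,A'\in\cA$. For every
sufficiently large $L$, there is a tame subgroup $M\geq M_0$ such that:
\begin{enumerate}[label=(\roman*)]
\item $M$ contains a finite-index subgroup of $\Stab(A)$ for every
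$A\in\cA$.
\item For each $m\in M\setminus M_0$, some $A\in\cA$ contains a geodesic of
length at least $L$ which lies within $c$ of every geodesic from $C$ to $mC$.
\item If $A'$ is a core and $M\cap\Stab(A')$ is infinite, then some
$M$-translate of $A'$ has infinite overlap with $C$, or has overlap at least
$L-2c$ with a member of $\cA$.
\item Let $E$ be convex, with $\ov(E,A)\leq b$ for all $A\in\cA$, and suppose
that $L>b+2(c+\kappa+d(C,E))$. Then, for $m$ and $A$ as in (ii), the set
$\pi_E(mC)$ lies within $c+\kappa$ of $\pi_E(A)$.
\end{enumerate}
\end{lem}
\begin{proof}
For $A\in\cA$, the group $J_A=M_0\cap\Stab(A)$ acts cocompactly on $A\cap C$.
By Lemma~\ref{lem:sep}, there is a finite-index subgroup $S_A\leq\Stab(A)$
containing $J_A$ such that each element of $S_A\setminus J_A$ moves $A\cap C$
to distance more than $L$ from itself. Choose these subgroups
$M_0$-equivariantly. Form the star of groups with center $M_0$ and with one
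leaf $S_A$, attached along $J_A$, for each orbit in $\cA$. Let $\widehat M$
be its fundamental group and $M$ the image of $\widehat M$ in $\Gamma$.

For $m\in\widehat M$, a geodesic in the Bass--Serre tree gives a chain of
cores
\[
 C=C_0,\ A_1,\ C_1,\ \ldots,\ A_n,\ C_n=mC.
\]
Consecutive terms meet, $\ov(A_i,A_{i+1})\leq b$, and $A_1\in\cA$ if
$n\geq1$. Let $\sigma_i\subset A_i$ be a shortest path from $A_i\cap C_{i-1}$
to $A_i\cap C_i$. Its length exceeds $L$. Given $x\in C$ and $y\in mC$, insert
geodesics $\tau_i\subset C_i$ to obtain a path
$\tau_0\sigma_1\tau_1\cdots\sigma_n\tau_n$ from $x$ to $y$.

A hyperplane crossing $\sigma_i$ crosses $A_i$ but neither of the two
intersections. Hence it crosses neither $C_{i-1}$ nor $C_i$. A subpath of
length at most $L$ lies in some $\sigma_i\tau_i\sigma_{i+1}$, where
$\sigma_0$ and $\sigma_{n+1}$ are empty. A hyperplane which it crosses twice
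must cross both $\sigma_i$ and $A_{i+1}$, and there are at most $b$ of these.
So our path is an $L$-local $(1,2b)$-quasigeodesic. By the local-to-global
principle \cite[Chapter~3]{CDP}, for large $L$ it is a quasigeodesic with
constants depending only on $\delta$ and $b$. It is thus within Hausdorff
distance $c_0=c_0(\delta,b)$ of every geodesic from $x$ to $y$. Put
$c=c_0+2\delta+1$. Taking $\sigma_1$ proves (ii), and (i) holds by
construction.

To prove tameness, take a copy of the $1$-skeleton of the corresponding core
for each vertex of the Bass--Serre tree. For each edge of the tree, join the
two copies of each vertex in the intersection of its two cores. The group
$\widehat M$ acts properly and cocompactly on the resulting connected graph.
Our path lifts to this graph with $2n$ additional edges, and $n$ is at most
its length. Therefore the orbit map $\widehat M\to X$ is a quasi-isometric
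embedding. The kernel of $\widehat M\to M$ is finite, and $M$ is tame.

For (iii), choose $\gamma\in\widehat M$ whose image has infinite order and
preserves $A'$. If $\gamma$ is conjugate into $M_0$ or some $S_A$, apply
Lemma~\ref{lem:overlap}(iii). Otherwise, for large $k$, the path from $x$ to
$\gamma^kx$ contains a segment $\sigma_i$ arbitrarily far from both ends.
Both ends are at distance $d(x,A')$ from the convex set $A'$. By thinness of
quadrilaterals, $\sigma_i$ lies within $c$ of $A'$. Hence
$\ov(A_i,A')\geq L-2c$.

For (iv), let $o\in C$ be closest to $E$ and let $y\in mC$. The ends of
$\sigma_1$ have projections to $E$ at distance at most $b$, so one end $u$
has $d(u,E)\geq(L-b)/2$. A geodesic from $o$ to $y$ contains a vertex $z$
within $c$ of $u$. Lemma~\ref{lem:shadow} gives
$d(\pi_E(y),\pi_E(z))\leq\kappa$, and (iv) follows.
\end{proof}

\begin{lem}[Joining subgroups away from a convex set]\label{lem:join}
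Let $E$ be convex, and let $M_1,\ldots,M_k$ be tame subgroups whose cores
have finite overlap with $E$. There is a tame subgroup which contains a
finite-index subgroup of each $M_i$, and whose cores have finite overlap
with $E$.
\end{lem}
\begin{proof}
By induction, assume that $k=2$. Choose cores $C$ for $M_1$ and $A$ for $M_2$
with a common vertex $o$, and put $F=C\cap A$. Lemma~\ref{lem:sep} gives a
finite-index subgroup $M_0\leq M_1$ such that
\[
 d(F,mF)>\kappa+2d(o,E)+\ov(E,C)\qquad(m\in M_0,\ mA\ne A).
\]
For such $m$, projection to $C$ shows that $d(A,mA)>\kappa$, so
$\ov(A,mA)\leq\kappa$. If $x\in mA$, then $z=\pi_C(x)$ lies in $mF$ and on a
geodesic from $o$ to $x$. Also
\[
 d(z,E)\geq d(z,o)-d(o,E)-\ov(E,C)>d(o,E)+\kappa.
\]
By Lemma~\ref{lem:shadow}, $\pi_E(mA)$ lies within $\kappa$ of $\pi_E(C)$.
Thus the union of the family $\cA=M_0A$ has bounded projection to $E$. Apply
Lemma~\ref{lem:comb} with $b$ and then $L$ large. Parts (i) and (iv) give the
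two required properties.
\end{proof}

\subsection{Cuts adapted to a malnormal family}

Fix a finite almost malnormal family $P_1,\ldots,P_q$ of infinite tame
subgroups. Choose a core for each, and let $\cC$ be the family of all
translates of these cores. By almost malnormality, their stabilizers are the
conjugates of the $P_j$. By Lemma~\ref{lem:overlap}, there is $b$ such that
distinct members of $\cC$ have overlap at most $b$. Let $c$ be the constant
of Lemma~\ref{lem:comb}.

\begin{Def}[Tame and adapted cuts]\label{def:cut}
A \emph{cut} is a partition of the vertices of $X$ into two nonempty sides.
We identify it with the set $\omega$ of edges joining the sides. It is
\emph{tame} if $\Stab(\omega)$ is tame and has finitely many orbits on
$\omega$. A tame cut is \emph{adapted} if each $A\in\cC$ satisfies one of the
following conditions:
\begin{enumerate}[label=(\alph*)]
\item $\Stab(\omega)\cap\Stab(A)$ has finite index in $\Stab(A)$;
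\item $\Stab(\omega)\cap\Stab(A)$ is finite, and one side of $\omega$
contains only finitely many vertices of $A$.
\end{enumerate}
\end{Def}

Every hyperplane defines a tame cut. A subgroup of $\Stab(\omega)$ with
finitely many orbits on $\omega$ has finite index, so tameness can be checked
on such a subgroup.

Let $\omega$ be a tame cut, put $M_0=\Stab(\omega)$, and let $\cA(\omega)$ be
the set of $A\in\cC$ for which (b) fails. Each such $A$ contains an edge of
$\omega$ or has infinite stabilizer in $M_0$. By Lemma~\ref{lem:overlap},
$\cA(\omega)$ consists of finitely many $M_0$-orbits. Choose a core $C$ for
$M_0$ which contains $\omega$ and meets all members of $\cA(\omega)$. For a
large $L>b+2c$, let $M$ be given by Lemma~\ref{lem:comb}. We call
\[
 \omega^+=\bigcup_{m\in M/M_0}m\omega
\]
an \emph{$L$-completion} of $\omega$.

\begin{lem}[Completions are adapted]\label{lem:completion}
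The set $\omega^+$ is an adapted cut. If $A\in\cC\setminus\cA(\omega)$ meets
$C$, then $\omega$ and $\omega^+$ induce the same partition of $A$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:comb}(ii), the sets $mC$, $m\in M/M_0$, are disjoint. A
closed path crosses each $m\omega$ an even number of times, so the same holds
for $\omega^+$. Thus $\omega^+$ is a cut, and it is tame because $M$ is.

Suppose that $A\in\cC$ meets both $C$ and $mC$, where $m\notin M_0$. Then $A$
contains a geodesic between them. It has overlap at least $L-2c>b$ with a
member of $\cA(\omega)$, and so equals that member. This proves the second
assertion.

If $A\in M\cA(\omega)$, then (a) holds by Lemma~\ref{lem:comb}(i). Otherwise
$M\cap\Stab(A)$ is finite by Lemma~\ref{lem:comb}(iii), and $A$ meets at most
one of the sets $mC$. So $\omega^+$ partitions $A$ in the same way as some
$m\omega$. Since $m^{-1}A\notin\cA(\omega)$, condition (b) holds.
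\end{proof}

Completed hyperplanes may fail to separate the ends of a geodesic which runs
along a member of $\cC$ for a long time. The next cuts detect where such a
geodesic leaves that member.

\begin{lem}[Cuts around a vertex of a core]\label{lem:annulus}
For every $A\in\cC$ and every vertex $v\in A$, there are an adapted cut and a
number $R$ with the following property. If $u\in A$ and $d(u,v)>R$, then
$\pi_A^{-1}(v)$ and $\pi_A^{-1}(u)$ lie on opposite sides of the cut.
\end{lem}
\begin{proof}
Put $\rho=b+c+2\kappa$. Let $\Sigma\subset A$ be a finite convex subcomplex
containing the $\rho$-ball of $A$ about $v$. The set $E=\pi_A^{-1}(\Sigma)$
is convex.

Put $r=(\kappa+2)\dim X$. Each of the finitely many vertices of $A$ at
distance $r$ from $\Sigma$ is separated from $\Sigma$ by $\kappa+2$ pairwise
disjoint hyperplanes, by Dilworth's theorem. For each such vertex, take the
one farthest from $\Sigma$. We obtain hyperplanes $W_1,\ldots,W_k$ which
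cross $A$ and satisfy $d(N(W_i),E)>\kappa$. Every vertex of $A$ at distance
at least $r$ from $\Sigma$ is separated from $v$ by some $W_i$.

By \eqref{eq:thin} and Lemma~\ref{lem:join}, some tame group $M_1$ contains a
finite-index subgroup of each $\Stab(W_i)$, and has a core $C_1$ with
$\ov(C_1,E)<\infty$. We may assume that $C_1$ contains $v$ and all the
$N(W_i)$. The set $C_1\cap E$ is finite, so only finitely many
$M_1$-translates of $N(W_i)$ meet $E$. Since $M_1\cap\Stab(W_i)$ is separable
in $M_1$, we can replace $M_1$ by a finite-index subgroup so that no such
translate meets $E$.

Let $D$ be the convex set of vertices which are not separated from $v$ by any
$M_1$-translate of any $W_i$. Let $\omega$ be the cut with side $D$. If
$m\in M_1$ and $mD$ meets $D$, then $mD=D$. The stabilizer of $D$ in $M_1$
therefore acts cocompactly on $D\cap C_1$. All edges of $\omega$ lie in
$C_1$, so $\omega$ is tame.

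The edges of $\omega$ miss $E$, and $\pi_A(D)$ lies within $r$ of $\Sigma$.
Thus $\pi_A(\omega)$ is bounded and at distance more than $\rho$ from $v$.
The set $D\cap A$ is finite, and $A$ contains a finite nonzero number of
edges of $\omega$. Hence $A\notin\cA(\omega)$.

We claim that $\pi_A(A')$ comes within $\kappa$ of $\pi_A(\omega)$ for each
$A'\in\cA(\omega)$. This is clear if $A'$ contains an edge of $\omega$.
Otherwise $J=\Stab(\omega)\cap\Stab(A')$ is infinite. Fix vertices $x$ of
$A'$ and $z$ of $\omega$. The orbit $Jz$ is unbounded and has bounded
projection to $A$, so some $j\in J$ has $d(jz,A)>d(x,z)+\kappa$.
Lemma~\ref{lem:shadow}, applied to $jx$ and $jz$, proves the claim.

Now take an $L$-completion $\omega^+$ with $L$ large. By the claim, the bound
$\ov(A,A')\leq b$, and Lemma~\ref{lem:comb}(iv) applied to the convex set
$A$, the set $\pi_A(\omega^+)$ lies within $\rho$ of $\pi_A(\omega)$. So it
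is bounded and omits $v$. Choose $R$ so that the $R$-ball about $v$ contains
this set and $D\cap A$. The two fibers in the statement are connected and
contain no edge of $\omega^+$. They contain $v$ and $u$, respectively, which
lie on opposite sides by Lemma~\ref{lem:completion}.
\end{proof}

\subsection{The dual cube complex and its fillings}

Put $\cP=\{B_1,\ldots,B_s,P_1,\ldots,P_q\}$. The added subgroups are
relatively quasiconvex, and the whole family is almost malnormal. Hence
$\Gamma$ is hyperbolic relative to $\cP$, and tame subgroups remain
relatively quasiconvex \cite[Theorems~1.1 and~1.3]{Yang}.

\begin{pro}[Making a malnormal family elliptic]\label{pro:dual}
The group $\Gamma$ acts cocompactly on a CAT(0) cube complex $Z$ with at
least one edge, so that every $P_j$ fixes a point and every $B_i$ is the
stabilizer of a vertex $z_i$. The stabilizer of any cell outside the orbits
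of the $z_i$ is finite, or has finite index in a conjugate of some $P_j$.
\end{pro}
\begin{proof}
Take a cut from Lemma~\ref{lem:annulus} for each of the finitely many orbits
of pairs $(A,v)$, and let $R$ work for all of them. For each orbit of
hyperplanes, take an $L$-completion with $L>R+2c$. Let $\Omega$ be the set of
all translates of these adapted cuts. Choose cores $C_\omega\supseteq\omega$
for their stabilizers, equivariantly. Each edge lies in $C_\omega$ for only
finitely many $\omega\in\Omega$.

Let $Z$ be the CAT(0) cube complex dual to $\Omega$ \cite{Sag,HrW14}. Its
hyperplanes correspond to the cuts. The vertices of $X$ map equivariantly to
vertices of $Z$, and the distance between two images is the number of cuts
separating them.

\smallskip\noindent\emph{Cocompactness.}
Suppose that $\omega,\omega'\in\Omega$ cross, meaning that all four
intersections of their sides are nonempty. If a hyperplane separated their
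cores, one of its halfspaces would lie in a side of $\omega$ and the other in
a side of $\omega'$. This would prevent crossing, so the cores meet. For any
common vertex $v$, choose $x$ separated from $v$ by both cuts. A geodesic
from $v$ to $x$ contains edges of both cuts. By convexity, its first edge
lies in both cores.

The cores of a finite pairwise crossing family thus have a common vertex $v$,
and all share an edge at $v$ with the first core $C_\omega$. There are
finitely many orbits of pairs $(\omega,v)$ with $v\in C_\omega$, and each
pair leaves finitely many possibilities for the other cuts. So there are
finitely many orbits of pairwise crossing families. Hence $Z$ is
finite-dimensional and the action is cocompact.

\smallskip\noindent\emph{The groups $P_j$ are elliptic.}
Let $P=\Stab(A)$ with $A\in\cC$, and fix a vertex $x\in A$. A cut separating
$x$ from $px$, $p\in P$, has an edge in $A$. Such cuts form finitely many
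$P$-orbits. Those satisfying (a) are finite in number. Each of the others has
a finite side in $A$, which must contain $x$ or $px$. Since $P$ acts properly
on $A$, only finitely many of these cuts have $x$ in their finite side, and
the number for $px$ is the same. Thus $P$ has a bounded orbit in $Z$, and it
fixes a point.

\smallskip\noindent\emph{Nonparabolic elements have unbounded orbits.}
Let $\gamma$ have infinite order and not be conjugate into a member of $\cP$.
A power of $\gamma$ translates along a bi-infinite geodesic $\ell\subset X$
\cite{Hag}. For $A\in\cC$, almost malnormality shows that no nontrivial power
of $\gamma$ preserves $A$. So $\pi_A(\ell)$ is bounded by
Lemma~\ref{lem:overlap}(iii). Since $\ell$ crosses each hyperplane at most
once, its two ends eventually project to vertices $v_-,v_+$ with
$d(v_-,v_+)=\diam\pi_A(\ell)$.

If this distance exceeds $R$ for some $A$, the cut chosen for $(A,v_+)$
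separates the ends of $\ell$. Otherwise take a hyperplane crossing $\ell$,
with cut $\omega$ and completion $\omega^+\in\Omega$. If $\ell$ contained an
edge of $\omega^+\setminus\omega$, then Lemma~\ref{lem:comb}(ii) would give
$\diam\pi_A(\ell)\geq L-2c>R$ for some $A$. So $\ell$ crosses $\omega^+$
exactly once.

In both cases some cut meets $\ell$ in a finite odd number of edges. Its
translates along $\ell$ show that $\gamma$ has unbounded orbits in $Z$.

\smallskip\noindent\emph{Cell stabilizers.}
An infinite subgroup of a relatively hyperbolic group either is parabolic or
contains a nonparabolic element of infinite order \cite{Bow,Tuk}. Hence every
infinite cell stabilizer is conjugate into a member of $\cP$. In particular,
$B_i$ is the full stabilizer of the image $z_i$ of its fixed vertex in $X$.

Let $S$ be the infinite stabilizer of a cell, and let $z$ be a vertex of that
cell. Suppose that $S\leq B_i$. If $z\ne z_i$, a finite-index subgroup of $S$
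preserves each of the finitely many hyperplanes separating $z$ from $z_i$.
This is impossible, because stabilizers of cuts are tame. So the cell
is $z_i$.

Suppose that $S\leq P_j$. A finite-index subgroup of $P_j$ fixes a vertex
$z'$. Each hyperplane separating $z$ from $z'$ is preserved by an infinite
subgroup of $P_j$. Since the cuts are adapted, it is preserved by a
finite-index subgroup of $P_j$. Hence a finite-index subgroup of $P_j$ fixes
$z$. This holds for every vertex of the cell, so $S$ has finite index
in $P_j$.
\end{proof}

\begin{thm}[Finite images of tame subgroups]\label{thm:finite}
Let $H_1,\ldots,H_k$ be tame, and let $F_i\subset\Gamma\setminus H_i$ be
finite. There is an admissible quotient in which each $H_i$ has finite image,
disjoint from the image of $F_i$.
\end{thm}
\begin{proof}
Let $H$ be the first infinite group in the list, and let $h\geq1$ be its
height. We find an admissible quotient in which the images of the $H_i$ are
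tame and disjoint from the images of the $F_i$, and the image of $H$ has
smaller height. Finitely many such steps prove the theorem.

Consider the $h$-element subsets of $\Gamma/H$ with infinite stabilizer. By
Lemma~\ref{lem:overlap}, a tame group has finitely many orbits of points of
$\Gamma/H$ at which its stabilizer is infinite. Applying this successively to
the stabilizers of one, two, or more points, we see that these subsets form
finitely many $\Gamma$-orbits. Let $P_1,\ldots,P_q$ be the stabilizers of
orbit representatives. They are tame. By maximality of $h$, two distinct
subsets have finite common stabilizer, so the family is almost malnormal.
Relative to $\cP$, the group $H$ has relative height at most $h-1$.

Let $Z$ be given by Proposition~\ref{pro:dual}. Use the trivial filling
kernel in each $B_i$ and a finite-index kernel in each $P_j$. The trivial
kernels meet all the conditions of Theorem~\ref{thm:filling}. The others can
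be chosen to meet them too, for $Z$ and all the pairs $(H_i,F_i)$. Indeed,
$P_j$ is residually finite, and its intersections with conjugates of the
$H_i$ are separable.

The quotient $\bar\Gamma=\Gamma/K$ acts cocompactly on the CAT(0) cube
complex $K\backslash Z$, with the images of the old cell stabilizers as cell
stabilizers. The images of the $P_j$ are finite and can be dropped from the
peripheral structure. Thus the quotient is admissible.

Each $\bar H_i$ is relatively quasiconvex and misses the image of $F_i$.
Since $H_i$ meets the conjugates of $B_1,\ldots,B_s$ in finite groups,
geodesics between its elements penetrate the horoballs of these conjugates to
bounded depth \cite[Proposition~A.6]{MMP}. By the last assertion of
Theorem~\ref{thm:filling}(iii), the same holds for $\bar H_i$. So $\bar H_i$
has finite intersection with every conjugate of $B_1,\ldots,B_s$, and it is
tame. In particular, the height of $\bar H$ equals its relative height, which
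is at most $h-1$.
\end{proof}

\section{Sparse markers and almost invariant sets of cosets}
\label{sec:markers}

\subsection{The marker coding}

Let $\cE$ be a $\Gamma$-invariant graph whose vertices are the edges of $X$,
chosen as follows. Two edges forming a corner of a square are adjacent. We
add finitely many orbits of adjacencies between edges with a common endpoint,
so that the edges at each vertex $v$ span a connected subgraph $\cE_v$. This
is possible because vertex stabilizers are finitely generated. The graph
$\cE$ is connected and has bounded degree, and $\Gamma$ acts on it properly
and cocompactly.

Given $R$, two hyperplanes are \emph{close} if they have dual edges at
distance at most $R$ in $\cE$. A \emph{coloring} is a map $\chi$ from the set
of hyperplanes to $\{0,\ldots,k\}$. An edge has the color of its hyperplane,
and the hyperplanes of color $0$ are the \emph{markers}. A \emph{block} at
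$v$ is a component of the subgraph of $\cE_v$ spanned by the edges of nonzero
color.

The next lemma is the only step in the proof of Theorem~\ref{thm:B} which
uses amenability of the $B_i$.

\begin{lem}[Sparse markers with bounded blocks]\label{lem:markers}
For all $\eta>0$ and $r\geq1$, there are integers $k$, $D$ and
$R\geq\max\{r,(\kappa+1)D\}$, a normal subgroup $K\lhd\Gamma$, and a random
coloring $\chi$ with $\Gamma$-invariant law such that:
\begin{enumerate}[label=(\roman*)]
\item $\Prob(\chi(W)=0)<\eta$ for every hyperplane $W$;
\item every block has at most $D$ edges;
\item distinct close hyperplanes never have the same nonzero color;
\item $\chi$ is $K$-invariant, and the hyperplanes close to a given one lie
in finitely many $K$-orbits;
\item every event determined by finitely many values of $\chi$ has rational
probability.
\end{enumerate}
\end{lem}
\begin{proof}
By Theorem~\ref{thm:finite}, there is an admissible quotient $\Gamma/K_1$ in
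which all hyperplane stabilizers have finite image. For some $n$, the edges
dual to any one hyperplane lie in at most $n$ orbits of $K_1$.

Let $v_0$ be the vertex with stabilizer $B=B_i$. Let $E_0$ be a set of
representatives for the $B$-orbits in $\cE_{v_0}$, and choose a finite
$T\subset B$ such that $TE_0$ contains all their neighbors in $\cE_{v_0}$.
Given a positive integer $t$ and $\theta>0$, choose a F\o lner set
$F\subset B$ with $|F|\geq t$ such that
$\partial F=\{f\in F:fT\not\subseteq F\}$ has at most $\theta|F|$ elements.

Select each coset of $K_1$ in $\Gamma$ independently with probability
$t/|F|$. Each element $\gamma$ of a selected coset defines a \emph{tile}
$\gamma FE_0$ at $\gamma v_0$, with \emph{border} $\gamma(\partial F)E_0$. An
edge at $v\in\Gamma v_0$ is \emph{bad at $v$} if it lies in no tile at $v$,
or lies in the border of a tile at $v$. A connected subset of $\cE_v$ with no
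bad edge is contained in one tile.

Since $B\cap K_1=1$, the elements taking $v_0$ to $v$ are selected
independently. An edge at $v$ lies in $\gamma FE_0$ for at least $|F|$ of
them. It lies in $\gamma(\partial F)E_0$ for at most $a\theta|F|$ of them,
where $a$ bounds the orders of edge stabilizers. So it is bad at $v$ with
probability at most $e^{-t}+a\theta t$. Choose $t$ and then $\theta$ to make
this less than $\eta/(4n)$. Do this independently for each $i$.

Call a hyperplane bad if one of its dual edges is bad at an endpoint. Badness
is $K_1$-invariant, so a hyperplane is bad with probability less than
$\eta/2$. Let $D$ bound the sizes of the tiles and the degrees of the
vertices with finite stabilizer. Put $R=\max\{r,(\kappa+1)D\}$.

For a hyperplane $W$, the elements $\gamma$ with $\gamma W$ close to $W$ form
finitely many double cosets of $\Stab(W)$. Apply Theorem~\ref{thm:finite} to
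the stabilizers of orbit representatives $W$, and to representatives of these
double cosets other than $\Stab(W)$. We obtain a kernel $K_2$ such that no
element of $K_2$ takes a hyperplane to a different close hyperplane. Put
$K=K_1\cap K_2$. It meets every hyperplane stabilizer in a finite-index
subgroup. So, for some $\Delta$, the hyperplanes close to a given one lie in
at most $\Delta$ orbits of $K$.

Choose $k>2\Delta/\eta$. Give each $K$-orbit of hyperplanes an independent
uniform label in $\{1,\ldots,k\}$. Put $\chi(W)=0$ if $W$ is bad or has the
same label as a different close hyperplane. Otherwise let $\chi(W)$ be its
label. Properties (i)--(iv) follow. Each value of $\chi$ depends on finitely
many independent choices with rational probabilities, which gives (v).
\end{proof}

\subsection{Periodic models of the coding}

Fix the data of Lemma~\ref{lem:markers}. From now on, a coloring means one of
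the outcomes of its construction. Following Agol, define equivalence
relations $\sim_W$ on colorings by induction on the color of $W$. We put
$\chi\sim_W\chi'$ if $\chi(W)=\chi'(W)$ and $\chi\sim_U\chi'$ for every $U$
close to $W$ with $\min\{\chi(U),\chi'(U)\}<\chi(W)$. In particular,
\begin{equation}\label{eq:inherit}
 \chi\sim_W\chi',\quad U\text{ close to }W,\quad\chi(U)<\chi(W)
 \quad\Longrightarrow\quad\chi\sim_U\chi'.
\end{equation}
By (iv) and (v), there are finitely many classes $\xi$ at $W$, and their
probabilities $\Prob(\xi)$ are rational. Each class determines the color
of $W$.

\begin{Def}[Types and flags]
A \emph{type} at a vertex $v$ is a triple
$\tau=(v,\beta,(\xi_e)_{e\in\beta})$, where $\beta$ is a block at $v$ for
some coloring and $\xi_e$ is the class of that coloring at $W_e$. A coloring
\emph{realizes} $\tau$ if it lies in every $\xi_e$, and $\Prob(\tau)$ is the
probability of this event. A \emph{flag} is a pair $(\tau,e)$ with
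$e\in\beta$, oriented away from $v$. It \emph{lies over} the pair
$(e,\xi_e)$.
\end{Def}

By \eqref{eq:inherit}, $\beta$ is a block for every coloring which realizes
$\tau$. There are finitely many $\Gamma$-orbits of types, and types have
finite stabilizers.

\begin{Def}[Patches and balanced lists]
Let $0\leq j\leq k$. A \emph{$j$-patch} consists of a convex subcomplex $Y$,
a subgroup $H\leq\Gamma$ preserving $Y$, and an $H$-equivariant choice of a
type $\tau_y$ at every vertex $y\in Y$, such that:
\begin{enumerate}[label=(P\arabic*)]
\item $H$ acts freely on the vertices of $Y$, with finitely many orbits;
\item the edges of $Y$ at $y$ are exactly the edges of color greater than $j$
in the block of $\tau_y$;
\item the types at the two ends of an edge $e$ of $Y$ give the same class
at $W_e$.
\end{enumerate}
The flags of the patch are all the flags $(\tau_y,e)$, whether or not $e$
lies in $Y$. A finite list of $j$-patches is \emph{balanced} if there is
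$t>0$ such that, for every flag $(\tau,e)$, the number of $H$-orbits of flags
in $\Gamma(\tau,e)$, summed over the list, is
$t\,\Prob(\tau)/|\Stab(\tau,e)|$.
\end{Def}

Since blocks are finite, the group $H$ of a patch acts cocompactly on $Y$ and
is tame.

Let $e$ be an oriented edge and $\xi$ a class of nonzero color at $W_e$. Each
coloring in $\xi$ realizes the type of exactly one flag over $(e,\xi)$. Sum
the defining identity of a balanced list over the $\Stab(e,\xi)$-orbits of
these flags. The orbit-stabilizer formula gives
\begin{equation}\label{eq:count}
 \#\{\text{orbits of flags of the list over }\Gamma(e,\xi)\}
 =\frac{t\,\Prob(\xi)}{|\Stab(e,\xi)|}.
\end{equation}
The right-hand side does not change when $e$ is reversed.

\begin{pro}[Filling all holes except the markers]\label{pro:periodic}
There is a balanced list of $0$-patches.
\end{pro}
\begin{proof}
A single vertex, with a type $\tau$ and the trivial group, is a $k$-patch.
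Take $t\,\Prob(\tau)/|\Stab(\tau)|$ copies for each orbit of types, where $t$
clears denominators. This list is balanced. We now pass from a balanced list
of $j$-patches, with $j\geq1$, to one of $(j-1)$-patches.

\smallskip\noindent\emph{Step 1: portals.}
Let $e$ be an oriented edge dual to $W$, and let $\xi$ be a class of color
$j$ at $W$. For $\chi\in\xi$, no hyperplane crossing $W$ has color $j$. By
\eqref{eq:inherit}, the set of those with color greater than $j$ depends only
on $\xi$. Let $F$ be the set of oriented edges obtained from $e$ by
repeatedly sliding across squares whose other hyperplane is in this set. We
call $F$, together with $\xi$, a \emph{portal}. It is determined by $\xi$ and
any one of its edges. Reversing all its edges gives a portal $F^-$.

Let $(\tau_y,e)$ be a flag of a $j$-patch $Y$, lying over $(e,\xi)$. We claim
that the edges dual to $W$ which start in $Y$ are exactly those of $F$, and
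that each belongs to a flag of $Y$ with class $\xi$.

Since $Y$ is convex and contains $y$ but not $e$, it is not crossed by $W$.
Let $f$ be an edge from $y$ to $y'$ which spans a square with $e$, and let
$\chi$ realize $\tau_y$. The edges $e,f$ are adjacent in $\cE_y$. So, by
(P2), $f$ lies in $Y$ exactly when $\chi(W_f)>j$. In that case, let $\chi'$
realize $\tau_{y'}$. By (P3) and \eqref{eq:inherit}, $\chi'\in\xi$. The edge
at $y'$ dual to $W$ thus has color $j$ and is adjacent to $f$. It lies in the
block of $\tau_{y'}$, with class $\xi$. Since $Y\cap N(W)$ is connected, the
claim follows by induction along paths.

We call $F$ a portal of $Y$. Distinct portals of $Y$ are dual to distinct
hyperplanes. Since $H$ has finitely many orbits of flags, it has finitely
many orbits of portals, and the stabilizer $H_F$ of $F$ in $H$ acts
cocompactly on $Y\cap N(W)$. So $H_F$ is quasiconvex in $H$. It has finite
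index in the stabilizer $\Gamma_F\leq\Gamma$ of the pair of portals
$\{F,F^-\}$, since edge stabilizers are finite.

\smallskip\noindent\emph{Step 2: malnormality.}
Suppose that distinct portals $F,F'$ of $Y$, dual to $W,W'$, have infinite
common stabilizer in $H$. Then $Y\cap N(W)$ and $Y\cap N(W')$ have infinite
overlap. By \eqref{eq:thin}, they are joined by a path in $Y$ with vertices
$y_0,\ldots,y_n$ and edges $e_1,\ldots,e_n$, where $n\leq\kappa$. Let
$e\in F$ start at $y_0$ and $e'\in F'$ start at $y_n$.

Consecutive terms of $e,e_1,\ldots,e_n,e'$ lie in a common block. So any two
terms are within $(\kappa+1)D\leq R$ in $\cE$, and their hyperplanes are
close. Let $\chi_i$ realize $\tau_{y_i}$. We have $\chi_0(W)=j$, and the
edges $e_i$ have larger colors. By (P3) and \eqref{eq:inherit}, $\chi_i(W)=j$
for all $i$. Thus $\chi_n(W)=\chi_n(W')=j$, contrary to
Lemma~\ref{lem:markers}(iii). Therefore the groups $H_F$, for representatives
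of the $H$-orbits of portals of $Y$, form an almost malnormal family in $H$.

\smallskip\noindent\emph{Step 3: equal stabilizers.}
Apply Theorem~\ref{thm:special}(ii) to this family in each patch. Only
finitely many subgroups $\dot H_F$ arise. We can therefore choose
finite-index normal subgroups $N_F=N_{F^-}\lhd\Gamma_F$,
$\Gamma$-equivariantly, which are contained in all the corresponding
$\dot H_F$. Replace each $H$ by the finite-index normal subgroup given by the
theorem. By normality, every portal $F$ of every patch now has $H_F=N_F$.

Passing to a subgroup of index $d$ multiplies all flag counts of a patch by
$d$. Repeating each patch a suitable number of times restores balance. We
then double the whole list.

\smallskip\noindent\emph{Step 4: matching.}
Let $m(F)$ be the number of $H$-orbits of portals in $\Gamma F$, summed over
the list. The number of orbits of flags belonging to these portals is
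$m(F)\,|N_F\backslash F|$. It is also the sum of \eqref{eq:count} over the
$\Gamma$-orbits of pairs $(e,\xi)$ whose portal is in $\Gamma F$. This sum is
unchanged by reversal, so $m(F)=m(F^-)$. These numbers are even, which
covers the case $\Gamma F=\Gamma F^-$.

Hence the orbits of portals in the list can be divided into pairs, with
representatives $F,F'$ such that $\gamma F'=F^-$ for some
$\gamma\in\Gamma$. Fix such an element for each pair. It conjugates $N_{F'}$
to $N_F$.

\smallskip\noindent\emph{Step 5: gluing.}
Form a graph of groups with a vertex group $H$ for each patch and an edge
group $N_F$ for each pair. Let $\widehat H$ be the fundamental group of a
component. The inclusions and the chosen elements $\gamma$ define a
homomorphism $\widehat H\to\Gamma$. They also assign, equivariantly, a
translate of a patch to each vertex of the Bass--Serre tree. The tree edges
at a vertex correspond bijectively to the portals of its patch. The two
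portals corresponding to one tree edge are reverses of each other.

Take the disjoint union of these translates. For each tree edge, join the two
patches by the product $(Y\cap N(W))\times[0,1]$ spanned by the portal. We
obtain a connected cube complex $\widehat Y$ and an equivariant map
$\widehat Y\to X$.

At a vertex $y$, the edges of $\widehat Y$ map bijectively to the edges of
color at least $j$ in the block of $\tau_y$. If some of them span a cube of
$X$, at most one has color $j$. The cube then lies in the old patch or in one
of the attached products. So the map is a local isometry, and it embeds
$\widehat Y$ as a convex subcomplex.

The group $\widehat H$ acts freely on the vertices of $\widehat Y$, so it
embeds in $\Gamma$. With the inherited types, $(\widehat Y,\widehat H)$ is a
$(j-1)$-patch. Its orbits of flags are those of the patches in the component.
The components therefore form a balanced list.
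\end{proof}

\subsection{Almost invariant sets}

\begin{thm}[Almost co-amenable tame subgroups]\label{thm:folner}
For every finite $S\subset\Gamma$ and every $\varepsilon\in(0,1)$, there are
a tame subgroup $H$ and a nonempty finite set $T\subseteq H\backslash\Gamma$
such that $|Ts\setminus T|\leq\varepsilon|T|$ for all $s\in S$.
\end{thm}
\begin{proof}
Fix an oriented edge $e_0$. Choose $r\geq1$ such that the $r$-ball $V$ about
$e_0$ in $\cE$ contains $Se_0$. Apply Lemma~\ref{lem:markers} with
$\eta=\varepsilon/|V|$, and take a balanced list of $0$-patches.

For a patch $(Y,H)$, let $T_Y$ be the finite set of cosets $H\gamma$ with
$\gamma e_0\subset Y$. The class of $Y$ at $\gamma e_0$ is $\gamma\xi$ for a
class $\xi$ of nonzero color at $W_{e_0}$. An $H$-orbit of flags over
$\Gamma(e_0,\xi)$ accounts for $|\Stab(e_0,\xi)|$ cosets with class $\xi$. By
\eqref{eq:count}, exactly $t\,\Prob(\xi)$ cosets in the whole list have
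class $\xi$.

Call $\xi$, and the corresponding cosets, \emph{good} if the colorings in
$\xi$ are nonzero on all of $V$. By \eqref{eq:inherit}, it is enough that one
of them is. Thus the list has at most $t$ cosets, of which at least
$(1-\varepsilon)t$ are good. Choose a patch for which $T=T_Y$ is nonempty and
the proportion of good cosets is at least $1-\varepsilon$.

It remains to show that $H\gamma s\in T$ when $H\gamma$ is good and $s\in S$.
Take a path $f_0,\ldots,f_n$ in $\cE$ from $\gamma e_0$ to $\gamma se_0$,
with $n\leq r$. We prove by induction that $f_i\subset Y$, and that the
colorings in the class of $Y$ at $f_i$ are nonzero on the whole path. This
holds for $i=0$. Suppose that it holds for $i$, let $y$ be the common
endpoint of $f_i$ and $f_{i+1}$, and let $\chi$ realize $\tau_y$. Then $\chi$
is nonzero on the path. So $f_{i+1}$ lies in the block of $\tau_y$, and hence
in $Y$. Its class contains $\chi$, and \eqref{eq:inherit} completes the
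induction.
\end{proof}

\section{Construction of the simple amenable overgroups}
\label{sec:construction}

\subsection{Amenable limits of admissible quotients}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $S$ be a finite generating set of $\Gamma_0=\Gamma$. Given
$\Gamma_{n-1}$, apply Theorem~\ref{thm:folner} to the image of $S$ with
$\varepsilon=2^{-n}$, obtaining $H$ and $T$. By Theorem~\ref{thm:finite},
there is an admissible quotient $\Gamma_n$ in which the image $\bar H$ is
finite. Including the trivial subgroup in that application, we keep the
elements of $F$ distinct.

Push the uniform probability measure on $T$ forward to
$\bar H\backslash\Gamma_n$, and spread the mass of each coset uniformly over
its elements. This gives a probability measure $\mu_n$ on $\Gamma_n$ with
\[
 \|\mu_ns-\mu_n\|_1\leq2^{1-n}\qquad(s\in S).
\]
The same inequality holds for its image in the direct limit $\Gamma_\infty$.
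By Reiter's criterion, $\Gamma_\infty$ is amenable. The map
$\Gamma\to\Gamma_\infty$ is injective on $F$ and on each $B_i$, because this
holds at every stage.

Suppose that the $B_i$ are torsion, and enumerate
$\Gamma=\{\gamma_1,\gamma_2,\ldots\}$. Every cyclic subgroup of
$\Gamma_{n-1}$ is then tame. At stage $n$, we also make the image of
$\langle\gamma_n\rangle$ finite. The limit is torsion.
\end{proof}

\subsection{A normally generated amalgam}

The first lemma follows the wreath product method of \cite{NN}, with a
torsion acting group as in \cite{BE}. We write $G'$ for the derived subgroup
of $G$.

\begin{lem}[A finitely generated overgroup]\label{lem:fg}
Every countable amenable group $G$ embeds in the derived subgroup of an
infinite finitely generated amenable group $K$, which is torsion if $G$ is.
\end{lem}
\begin{proof}
We first embed $G$ in $G_1'$, with $G_1$ infinite, countable and amenable. If
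$G$ is torsion, let $G_1$ be the direct limit of the regular wreath products
$G\wr(\Z/1\times\cdots\times\Z/n)$, with diagonal embeddings of the base
groups. This group is torsion. If $g$ has order $n$, the constant function
$g$ is a commutator of a generator of $\Z/n$ and the function $i\mapsto g^i$.

Otherwise, let $G_1$ be the semidirect product of $\Z$ with the group of
functions $\Z\to G$ which are eventually constant in both directions. This
function group is a directed union of finite powers of $G$, so $G_1$ is
amenable. Every function supported at $0$ is a commutator of the shift and a
step function.

Let $G_2\leq G_1\wr\Sym(3)$ be generated by all the involutions
$h_1,h_2,\ldots$ of this wreath product. It contains all elements
$(a,a^{-1},1)$ and $(b,1,b^{-1})$. Their commutators show that $G_2'$
contains a copy of $G_1'$.

Let $T$ be the Gupta--Sidki $3$-group \cite{GS}. It is infinite, finitely
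generated and amenable \cite{BKN}. Choose distinct $x_1,x_2,\ldots\in T$ such
that the elements $x_ix_j^{-1}$, $i\ne j$, are pairwise distinct. At each
step only finitely many choices $x$ are excluded. Indeed, the equation
$xx_j^{-1}=x_ix^{-1}$ is equivalent to $(xx_j^{-1})^2=x_ix_j^{-1}$, and
square roots in $T$ are unique.

Define $f:T\to G_2$ by $f(x_i)=h_i$ and $f=1$ elsewhere. Let
$K=\langle f,T\rangle$ in the unrestricted wreath product. The supports of
two distinct left translates of $f$ share at most one point. Modulo its
finitely supported functions, $K$ is therefore an extension of an elementary
abelian $2$-group by $T$. So $K$ is amenable, and it is torsion if $G_2$ is.

For $i\ne j$, the commutator of the translates $x_i^{-1}f$ and $x_j^{-1}f$ is
supported at $1$, with value $[h_i,h_j]$. Conjugating by the translates
$x_l^{-1}f$ shows that $K'$ contains a copy of $G_2'$.
\end{proof}

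\begin{pro}[The initial amalgam]\label{pro:amalgam}
Let $G$ be countable and amenable. There is a two-generated amalgam
$\Gamma=B*_\Lambda\Alt(N)$ such that $B$ is an infinite finitely generated
amenable group containing $G$, and every nontrivial element of $G$ normally
generates $\Gamma$. If $G$ is torsion, so is $B$.
\end{pro}
\begin{proof}
Take $K$ from Lemma~\ref{lem:fg}. Let $A=\Alt(5)\wr K$ be the restricted
wreath product, with generators $a_1,\ldots,a_n$, and let $Q\leq A$ be the
copy of $\Alt(5)$ at the identity of $K$. Put $m=4n+1$. Inside
$A\wr\Sym(m)$, define
\[
 \Lambda=Q\wr\Sym(m),\qquad
 w=(a_1,\ldots,a_n,a_1^{-1},\ldots,a_n^{-1},1,\ldots,1),\qquad
 B=\langle\Lambda,w\rangle.
\]
The group $B$ is amenable, and it is torsion if $K$ is.

Two permuted copies of $w$ can be placed so that they overlap only in the
first coordinate, with entries $a_i$ and $a_j$ there. Their commutator is
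$([a_i,a_j],1,\ldots,1)$. Conjugating by further permuted copies shows that
$B$ contains $A'$ in the first coordinate. We use this to regard
$G\leq K'\leq A'$ as a subgroup of $B$. Since $A'$ is infinite, so is $B$.

Write $\mathbf a=(a_1,\ldots,a_n)$. In the first $3n$ coordinates,
\[
 (\mathbf a,\mathbf a^{-1},1)
 =(\mathbf a,1,\mathbf a^{-1})(1,\mathbf a^{-1},\mathbf a).
\]
Modulo the normal closure of $\Lambda$, this reads $w=w^2$. Hence $\Lambda$
normally generates $B$.

Let $s\in\Sym(m)$ exchange the first two groups of $n$ coordinates, so that
$ws$ is an involution. Let $u$ have order three in the last copy of $Q$, and
put $x=wsu$. Then $x^3=ws$ and $1\ne x^2\in\Lambda$. In particular,
$B=\langle\Lambda,x\rangle$. Embed the finite group $\Lambda$ as a proper
subgroup of $\Alt(N)$, with $N\geq5$. Every nontrivial element of a finite
simple group belongs to a generating pair \cite{GK}, so
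$\Alt(N)=\langle x^2,y\rangle$ for some $y$. Then $x$ and $y$ generate
$\Gamma=B*_\Lambda\Alt(N)$.

Finally, let $1\ne g\in G$, and work in the first coordinate. The group
$gQg^{-1}$ commutes with $Q$. For noncommuting $p,q\in Q$, the normal closure
of $g$ therefore contains
\[
 [gpg^{-1}p^{-1},q]=[p^{-1},q]\in\Lambda\setminus\{1\}.
\]
It then contains the simple group $\Alt(N)$, hence $\Lambda$, and hence $B$.
\end{proof}

\subsection{Proofs of the embedding results}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Replacing $G$ by $G\times\bigoplus_{\mathbb N}\Z/2$, we may assume that it is
infinite. Take $\Gamma$ from Proposition~\ref{pro:amalgam}. Its action on the
Bass--Serre tree satisfies \Cam\ by \cite{Bow}. Theorem~\ref{thm:B} gives a
nontrivial amenable quotient, which is torsion if $G$ is. Being finitely
generated, this quotient has a maximal proper normal subgroup. So $\Gamma$
has a two-generated simple amenable quotient, again torsion if $G$ is. The
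kernel is a proper normal subgroup of $\Gamma$, and therefore meets $G$
trivially.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
By Lemma~\ref{lem:fg}, embed $G_i$ in an infinite finitely generated amenable
group $K_i$. By the normal form theorem, $G_1*_CG_2$ embeds in $K_1*_CK_2$.
The action of the latter on its Bass--Serre tree satisfies \Cam. Both
assertions now follow from Theorem~\ref{thm:B}.
\end{proof}

\end{document}
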